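\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}

\begin{document}

\title{A Schur-type theorem for sums of five cubes}
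\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite colouring of the positive integers contains a monochromatic solution to $x_1^3+\dots+x_5^3=x_0^3$ in distinct integers. Earlier work required at least seven cubes on the left, and five is out of reach of any argument that rests on a restriction estimate. We fibre the cubic into quadric surfaces instead. We show that Gowers norms control arbitrarily many linear forms on these surfaces, although they contain no real lines.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An equation is \emph{partition regular} if every finite colouring of $\N$ yields a solution whose coordinates are distinct and of one colour. Schur proved this for $x+y=z$. Erd\H{o}s and Graham asked about $x^2+y^2=z^2$, and their question has prompted a systematic study of the diagonal equations
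\begin{equation}\label{diag}
c_1x_1^k+\dots+c_sx_s^k=0 .
\end{equation}
Browning and Prendiville \cite{BP} used Green's transference principle \cite{Green} to treat squares in $s\geq5$ variables whose coefficients sum to zero. They suggested that cubes should follow when $s\geq9$, and Chow's work \cite{Chow} confirmed that the method extends to higher powers. Chow, Lindqvist and Prendiville \cite{CLP} then showed that, in sufficiently many variables, \eqref{diag} is partition regular exactly when some non-empty set of coefficients sums to zero. For cubes they require $s\geq8$. Thus the equation expressing a cube as a sum of seven or more cubes is partition regular, and to our knowledge nothing was known for fewer summands.

\begin{theorem}\label{main}
The equation
\begin{equation}\label{fermat}
x_0^3=x_1^3+x_2^3+x_3^3+x_4^3+x_5^3
\end{equation}
is partition regular. More generally, if $G$ is a form that does not vanish identically on the hypersurface \eqref{fermat}, then every finite colouring of $\N$ has a monochromatic solution with $G(\mathbf x)\neq0$.
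\end{theorem}

Six variables is beyond the natural limit of the earlier method. That method needs a restriction estimate
$$
\int_\T\Big|\sum_{x\leq P}a_xe(\theta x^3)\Big|^p\,\mathrm d\theta\ll P^{p-3}\qquad(|a_x|\leq1),
$$
or an analogue over a large subset of $[P]$, at some exponent $p<s$. This is false for $2\leq p<6$, as one sees by comparison with the second moment. Progress in Waring's problem, for which see Davidson \cite{Davidson}, cannot remove this obstruction.

The other standard approach finds a linear subspace of solutions and applies the theorem of Szemer\'edi or Rado within it (see \cite[\S1]{BP} and \cite{Lefmann}). This fails too. The positive solutions of \eqref{fermat} form a strictly convex hypersurface in projective space, which contains no line segment.

What the hypersurface does contain is a family of quadric surfaces without real lines. Such a surface is parametrised by binary Hermitian forms over an imaginary quadratic field. Our main analytic result is a generalised von Neumann theorem in this setting, with no restriction on the number of forms.

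\begin{theorem}\label{gvn}
Let $K$ be an imaginary quadratic field with ring of integers $\cO$. Let $L_1,\dots,L_s$ be Hermitian forms on $K^2$ taking integer values on $\cO^2$. Suppose that $L_1$ is non-degenerate, has a non-trivial zero in $K^2$, and is not proportional to any other $L_j$. For every $\eps>0$ there are $d\in\N$ and $\delta>0$ such that, for all large $N$ and all $f_1,\dots,f_s:\Z\to[-1,1]$,
$$
\Big|\sum_{u\in\cO^2,\ |u|\leq N}\ \prod_{j=1}^sf_j(L_j(u))\Big|\geq\eps N^4
\quad\implies\quad\|f_1\|_{U^d[-CN^2,CN^2]}\geq\delta .
$$
Here $C$ depends only on $L_1$.
\end{theorem}

The proof compares entropies. We arrange the points $u$ in finite families on which each of $L_2,\dots,L_s$ takes few distinct values, while the values of $f_1(L_1)$ behave like independent random signs. A short description cannot predict many independent signs.

Several ingredients have antecedents. The families are generated by quotients of conjugate primes, a device that descends from K\'atai's criterion \cite{Katai} as used by Frantzikinakis and Host \cite{FH}. The entropy comparison is a finitary form of Furstenberg's disjointness of Bernoulli and zero entropy systems \cite{Furstenberg}, and is close in spirit to Tao's use of entropy in \cite{TaoChowla}. A sampling argument is borrowed from the work of Katz and Trevisan on locally decodable codes \cite{KT}. Pairing cubes to obtain a quadratic form is the idea behind the proofs of the seven cubes theorem by Linnik and Watson \cite{Watson}. Finally, arithmetic regularity is developed as a substitute for transference by Chow, Prendiville and Vazquez \cite{CPV}.

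We record what is not achieved. Our argument gives no bound for the Rado numbers of \eqref{fermat}. It uses the division of the variables into three pairs, and so does not treat sums of three, four or six cubes. Nor does it address ternary equations such as $x^2+y^2=2z^2$, for which see \cite{FKM,HMPY}.

\section{The structure of our argument}\label{structure}

We work in an ultrapower, following the conventions of \cite[Appendix A]{GTZ}. The parameter $X$ is unbounded, $N:=X^{1/2}$, and $o(1)$ denotes an infinitesimal. Integer variables, functions of them, and frequencies $\theta$ are limit objects. Forms, moduli, finite sets of primes and constants such as $\eps$ are standard, and $\Q$ always means the standard rationals. We integrate with respect to Loeb measure, and extend functions on the integers to the rationals by zero.

\begin{definition}[Uniform]
A bounded function supported on integers of size $O(X)$ is \emph{uniform} if all of its normalised Gowers norms are $o(1)$.
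\end{definition}

Uniformity is preserved by dilating the variable by a non-zero rational.

\begin{definition}[Tame and null]
A \emph{tame weight} is a function on a lattice in $K^2$ that depends only on $u/N$ and on the class of $u$ to a standard modulus, and is compactly supported and Riemann integrable in $u/N$. A set is \emph{tame} if its indicator function is. A bounded function $F$ is \emph{null} if $\sum_u\vartheta(u)F(u)=o(N^4)$ for every tame weight $\vartheta$.
\end{definition}

To check that a function is null, it suffices to test against tame sets. Theorem \ref{gvn} follows from the next result on taking the ultralimit of a sequence of counterexamples.

\begin{proposition}[Configuration control]\label{control}
Let $L_1,\dots,L_s$ be Hermitian forms on $K^2$, with $L_1$ as in Theorem \ref{gvn}. If $f_1,\dots,f_s$ are real and bounded, and $f_1$ is uniform, then $\prod_jf_j(L_j(u))$ is null.
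\end{proposition}

A real polynomial in variables of size $O(Y)$ is \emph{major} if each coefficient of degree $d\geq1$ lies in $\Q+O(Y^{-d})$. We take $Y=X$ for polynomials in one integer variable, and $Y=N$ for polynomials in $u\in K^2\cong\Q^4$. By Weyl's theorem \cite[\S1.1]{TaoBook}, if $P$ is not major then $e(P)$ has mean $o(1)$ on every residue class in every box of side $\asymp Y$. We write $\V_d$ for the $\Q$-vector space of limit reals modulo $\Q+O(X^{-d})$.

\begin{definition}[Cubic factor]
The \emph{cubic factor} is the $\sigma$-algebra on integers $x=O(X)$ generated by $x/X$, by the residues of $x$ to standard moduli, and by all phases $e(\theta x^3)$. We write $f^\sharp$ for the conditional expectation of $f$ on this factor.
\end{definition}

Proposition \ref{control} is proved in \S\ref{s:control}. In \S\ref{s:quadrics} we find many quadric surfaces in \eqref{fermat} on which it applies to all six coordinates at once. In \S\ref{s:weights} we put measures on these surfaces whose marginals are not too concentrated. In \S\ref{s:nil} we show that, on a sufficiently general quadric, every function $f$ may be replaced by $f^\sharp$.

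At that point the colour classes depend essentially on $x^3$ alone, and the problem becomes linear. We solve the linear problem in \S\ref{s:W} and transfer the solution back in \S\ref{s:proof}. The quadric is chosen last, in terms of the colouring.

\section{Configuration control}\label{s:control}

Write $u=(\alpha,\beta)$. In this section we may assume that all functions are bounded by $1$. Rescaling and discarding $O(N^4/R^2)$ points, we may also assume that our weights are supported where
\begin{equation}\label{support}
u\in\cO^2,\qquad|\alpha|\leq RN,\qquad N/R\leq|\beta|\leq RN .
\end{equation}
We begin with the entropy comparison.

\begin{lemma}\label{entropy}
Let $I$ be a finite set and let $\xi$ be a random vector in $[-1,1]^I$ such that $\E\prod_{i\in J}\xi_i=o(1)$ for every non-empty $J\subset I$. For any finite $\cA\subset[-1,1]^I$ we have
$$
\E\max_{a\in\cA}\Big|\frac1{|I|}\sum_{i\in I}a_i\xi_i\Big|\leq2\sqrt{\frac{\log(2|\cA|)}{|I|}}+o(1).
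$$
\end{lemma}

\begin{proof}
Let $\lambda$ be the square root on the right. We may assume that $\lambda\leq1/2$. Since $e^{x-x^2}\leq1+x$ for $|x|\leq1/2$,
$$
\E\exp\Big(\pm\lambda\sum_ia_i\xi_i\Big)\leq e^{\lambda^2|I|}\,\E\prod_i(1\pm\lambda a_i\xi_i)=e^{\lambda^2|I|}+o(1).
$$
Sum over $a$ and both signs, and apply Jensen's inequality.
\end{proof}

We use the following case of a theorem of Kravitz, Kuca and Leng \cite[Theorem 1.1]{KKL}, which builds on \cite{Peluse,TZ}. For each finite non-empty $Y\subset\Z$ there is $d$ such that
\begin{equation}\label{kkl}
\sum_x\sum_{z=O(N)}\prod_{y\in Y}g_y(x+yz^2)=o(NX)
\end{equation}
whenever the $g_y$ are bounded, are supported on integers of size $O(X)$, and one of them has $U^d$-norm $o(1)$.

\begin{lemma}[Parallel forms]\label{parallel}
Let $f$ be real and uniform, let $\gamma\in\cO\setminus\{0\}$, and let $Y\subset\Z$ be finite and non-empty. Then $\prod_{y\in Y}f\big(\Tr(\gamma\alpha\bar\beta)+y|\beta|^2\big)$ is null.
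\end{lemma}

\begin{proof}
Put $F_\beta(x):=\prod_yf(x+y|\beta|^2)$ and $\Delta_kF(x):=F(x)F(x+k)$. We first claim that
\begin{equation}\label{fourier}
\sum_{|\beta|\leq RN}\|\hat F_\beta\|_\infty=o(N^4).
\end{equation}
We have $\|\hat F_\beta\|_\infty^4\ll X\sum_{x,k,k'}\Delta_k\Delta_{k'}F_\beta(x)$, and the sum on the right is non-negative. Write $4|\beta|^2=z_1^2+|{\operatorname{disc}K}|z_2^2$ and dilate $f$ by $4$. By positivity we may then sum over all $z_1,z_2=O(N)$. For fixed $z_2,k,k'$, the sum over $x$ and $z_1$ has the shape \eqref{kkl}, with each $g_y$ a translate of $\Delta_k\Delta_{k'}f$. As $\|f\|_{U^{d+2}}=o(1)$, this function has $U^d$-norm $o(1)$ for almost all $k,k'$. The claim follows by H\"older's inequality.

Fix a basis $1,\omega$ of $\cO$. Any tame weight can be approximated in mean by linear combinations of weights $\vartheta_1(\beta)T(\alpha)$. Here $T$ is supported on a coset of some $m\cO$, where it is given by
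$$
T\big(\alpha^*+m(n_1+n_2\omega)\big)=(1-|n_1|/H)_+(1-|n_2|/H)_+,\qquad H\asymp N.
$$
On this coset $\Tr(\gamma\alpha\bar\beta)=x^*+A_1n_1+A_2n_2$, where $\beta\mapsto(A_1,A_2)$ is an injective linear map to $\Z^2$. Fourier inversion and the positivity of the Fej\'er kernel give
\begin{align*}
\Big|\sum_\alpha T(\alpha)F_\beta(\Tr(\gamma\alpha\bar\beta))\Big|
&\leq\|\hat F_\beta\|_\infty\,\#\{|n_1|,|n_2|<H:A_1n_1+A_2n_2=0\}\\
&\ll\|\hat F_\beta\|_\infty\gcd(A_1,A_2).
\end{align*}
Only $O(N^2/B)$ values of $\beta$ have $\gcd(A_1,A_2)>B$, and these contribute $O(N^4/B)$ trivially. The others contribute $o(N^4)$ by \eqref{fourier}. Since $B$ is arbitrary, the lemma follows.
\end{proof}

Next we treat any number of forms that vanish at $(1,0)$. We shall use the fact that, for any $m$, the primes $p=\pi\bar\pi$ that split into principal ideals with $\pi\equiv1\bmod m$ have divergent reciprocal sum.

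\begin{lemma}[Concurrent forms]\label{concurrent}
For $0\leq i\leq M$ let $\ell_i:=\Tr(\gamma_i\alpha\bar\beta)+\mu_i|\beta|^2$, where $\gamma_i\in K^\times$ and $\mu_i\in\Q$. Suppose that $\gamma_i\notin\Q\gamma_0$ for $i\geq1$. If the $f_i$ are real and bounded, and $f_0$ is uniform, then $\prod_if_i(\ell_i(u))$ is null.
\end{lemma}

\begin{proof}
We may suppose that $\gamma_i\in\cO$ and $\mu_i\in\Z$. Let $\vartheta$ be the indicator function of a tame subset of \eqref{support}. Implied constants may depend on $R$ and the forms. Let $\cS$ be a finite set of large split primes $p=\pi\bar\pi$. Those $\beta$ with $p^2\mid|\beta|^2$ for some $p\in\cS$ contribute $O(N^4\sum_{\cS}p^{-2})$, and we discard them.

\emph{Reparametrisation.} Let $D$ be the product of the $p\in\cS$ dividing $|\beta|^2$, and let $\omega=\omega(D)$ be their number. Then $\beta=\lambda\beta_1$, where $|\beta_1|^2$ is coprime to $\cS$, and $\lambda$ is one of the $2^\omega$ products formed by choosing $\pi$ or $\bar\pi$ for each $p\mid D$.

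Let $\alpha_1$ run over the elements of $\cO$ for which $\alpha_1/\beta_1$ lies in a fixed fundamental parallelogram of $\cO$. Each element of $\cO$ is uniquely of the form $D\alpha_1+h\beta_1$ with $h\in\cO$, and it is divisible by $\bar\lambda$ if and only if $h$ is. We may therefore write
$$
u=\big((D\alpha_1+h\beta_1)/\bar\lambda,\ \lambda\beta_1\big),\qquad h\in\bar\lambda\cO,\quad h=O(D).
$$
In these coordinates
$$
\ell_i(u)=D\ell_i(\alpha_1,\beta_1)+y_i(h)|\beta_1|^2,\qquad y_i(h):=\Tr(\gamma_ih).
$$
Each $y_i(h)$ lies in an interval of integers $J$ with $|J|\asymp D$.

Fix $D$. Partition the pairs $(\alpha_1,\beta_1)$ into finitely many tame cells, on each of which $\vartheta(u)=\vartheta(\lambda,h)$ depends only on $(\lambda,h)$. The contribution of one pair is $2^\omega\sum_{y\in J}\xi_yb_y$, where
$$
\xi_y:=f_0\big(D\ell_0(\alpha_1,\beta_1)+y|\beta_1|^2\big),\qquad
b_y:=2^{-\omega}\sum_{\substack{\lambda,h\\y_0(h)=y}}\vartheta(\lambda,h)\prod_{i=1}^MF_i(y_i(h)).
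$$
Here the $F_i:J\to[-1,1]$ are certain functions depending on the pair. We bound the supremum over all $F_i$, and by multilinearity we may take them to be $\pm1$-valued. By Lemma \ref{parallel}, the vector $\xi$ satisfies the hypothesis of Lemma \ref{entropy} on every cell of positive density.

Let $h^*$ generate the kernel of $y_0$ on $\cO$. Since the primes of $\cS$ are large, $\bar\lambda\mid nh^*$ implies $D\mid n$. So each $\lambda$ contributes $O(1)$ terms to $b_y$, whence $b_y=O(1)$.

\emph{Sampling.} We show that the vectors $b$ are close to a small set. Let $0<\eta<1/10$. Form a random subset $\mathcal V\subset[M]\times J$ by including each element independently with probability $\eta$. Define $b_y^{\mathcal V}$ by retaining only those terms of $b_y$ for which every $(i,y_i(h))$ lies in $\mathcal V$, and multiplying by $\eta^{-M}$. Its expectation is $b_y$.

If $h\neq h'$ and $y_0(h)=y_0(h')$, then $y_i(h)\neq y_i(h')$ for every $i\geq1$. Hence such $h,h'$ are retained independently. Put $\rho(h):=\#\{\lambda:\bar\lambda\mid h\}$. If $\lambda$ and $\lambda'$ differ precisely at the primes dividing $d$, then $O(D/d)$ values of $h$ are divisible by both $\bar\lambda$ and $\bar\lambda'$. Consequently
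$$
\sum_y\operatorname{Var}(b^{\mathcal V}_y)\leq\eta^{-M}4^{-\omega}\sum_{h=O(D)}\rho(h)^2
\ll\eta^{-M}2^{-\omega}D\prod_{p\mid D}\Big(1+\frac1p\Big)\leq\eta^{-M}(2/3)^\omega D.
$$
By Markov's inequality there is a choice of $\mathcal V$ with $|\mathcal V|\ll\eta D$ and
$$
\frac1{|J|}\sum_y|b_y-b_y^{\mathcal V}|\ll\eta^{-M/2}(2/3)^{\omega/2}.
$$
This remains true after truncating $b^{\mathcal V}$ to have entries $O(1)$. On a given cell, $b^{\mathcal V}$ is determined by $\mathcal V$ and the signs $F_i(y)$ for $(i,y)\in\mathcal V$. There are thus at most $\exp(O(\eta\log(1/\eta)D))$ possibilities for it.

\emph{Conclusion.} Lemma \ref{entropy} shows that the mean contribution of a pair $(\alpha_1,\beta_1)$ is
$$
\ll2^\omega D\Big(\sqrt{\eta\log(1/\eta)}+\eta^{-M/2}(2/3)^{\omega/2}\Big).
$$
Each $\beta_1$ accounts for $2^\omega$ values of $\beta$ and $O(N^2/D)$ values of $\alpha_1$. The mean of $(2/3)^{\omega/2}$ over $\beta$ is $O(\prod_{\cS}(1-c/p))$ for an absolute $c>0$. The whole sum is therefore
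$$
\ll N^4\Big(\sum_{p\in\cS}p^{-2}+\sqrt{\eta\log(1/\eta)}+\eta^{-M/2}\prod_{p\in\cS}(1-c/p)\Big).
$$
We make this arbitrarily small by choosing first $\eta$ and then $\cS$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{control}]
The zeros of $L_1$ in $\mathbb P^1(K)$ are the rational points of a smooth conic. There are infinitely many, and each other $L_j$ vanishes at no more than two of them. After a change of basis we may therefore assume that
$$
L_1=\Tr(\gamma\alpha\bar\beta)+\mu|\beta|^2,\qquad L_j=\lambda_j|\alpha-s_j\beta|^2+\mu_j|\beta|^2\quad(j\geq2),
$$
with $\gamma\neq0$ and $s_j\in K$. Let $\vartheta$ be the indicator function of a tame subset of \eqref{support}.

Choose $m\in\N$ so that every $ms_j$ lies in $\cO$, and so that a fundamental parallelogram $\mathcal P$ of $m\cO$ contains the disc about $0$ of radius $R^2+2\max|s_j|$. Then $\cD(\beta):=\{\alpha\in\cO:\alpha/\beta\in\mathcal P\}$ is a complete set of residues modulo $m\beta$, and it contains every $\alpha$ with $\vartheta(\alpha,\beta)\neq0$.

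\emph{The families.} Let $\cS$ be a finite set of split primes $p=\pi\bar\pi$ with $\pi\equiv1\bmod m^2$. Let $\cS_\beta$ consist of those that do not divide $|\beta|^2$. For $E\subset\cS_\beta$ put $t_E:=\prod_{p\in E}\bar\pi/\pi$, and define $\alpha_E\in\cD(\beta)$ by $\alpha_E\equiv t_E\alpha\bmod m\beta$. The map $\alpha\mapsto\alpha_E$ permutes $\cD(\beta)$. The sum to be estimated is therefore
\begin{equation}\label{families}
\sum_\beta\sum_{\alpha\in\cD(\beta)}2^{-|\cS_\beta|}\sum_{E\subset\cS_\beta}\xi_Ea_E,
\end{equation}
where
$$
\xi_E:=\vartheta(\alpha_E,\beta)f_1(L_1(\alpha_E,\beta)),\qquad
a_E:=1_{|\alpha_E/\beta|\leq R^2}\prod_{j\geq2}f_j(L_j(\alpha_E,\beta)).
$$
We have $\alpha_E=t_E\alpha+\nu_E\beta$, where $\nu_E$ is a bounded element of $m(\prod_{p\in E}\pi)^{-1}\cO$. It thus takes finitely many values, each on a tame set.

\emph{Repeated values.} Call $p\in\cS_\beta$ \emph{available} for $(j,E)$ if $m(\alpha_E-s_j\beta)$ is divisible by $\pi$ when $p\notin E$, or by $\bar\pi$ when $p\in E$. Let $\omega_j(E)$ be the number of available primes. Suppose that $|\alpha_E/\beta|\leq R^2$ and that $E'$ is a set of available primes. Put $t:=t_{E\triangle E'}/t_E$ and
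$$
\alpha':=s_j\beta+t(\alpha_E-s_j\beta).
$$
Here $t=\bar\varpi/\varpi$, where $\varpi\equiv1\bmod m^2$ and $\varpi\mid m(\alpha_E-s_j\beta)$. It follows that $\alpha'\in\cO$, and that $\alpha'-t\alpha_E=(1-t)s_j\beta\equiv0\bmod m\beta$. Moreover $|\alpha'/\beta|\leq R^2+2|s_j|$. Hence $\alpha'=\alpha_{E\triangle E'}$.

Since $|t|=1$, the form $L_j$ takes the same value at $(\alpha',\beta)$ as at $(\alpha_E,\beta)$. The same primes are available for $(j,E\triangle E')$ as for $(j,E)$. So the sets $E$ with $|\alpha_E/\beta|\leq R^2$ are covered by disjoint subcubes, of sizes $2^{\omega_j(E)}$, on each of which $L_j$ is constant. The total number of subcubes, over all $j\geq2$, is at most
$$
H:=\sum_{j\geq2}\sum_{E\subset\cS_\beta}2^{-\omega_j(E)}.
$$

\emph{Conclusion.} Partition the pairs $(\alpha,\beta)$ into finitely many tame cells, on which $\cS_\beta$, the $\nu_E$, the conditions $|\alpha_E/\beta|\leq R^2$ and the available primes are all constant. On one cell, the vector $(a_E)$ lies in the convex hull of $2^H$ fixed vectors in $[-1,1]^{2^{|\cS_\beta|}}$. On the other hand,
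$$
L_1(\alpha_E,\beta)=\Tr(\gamma t_E\alpha\bar\beta)+(\mu+\Tr(\gamma\nu_E))|\beta|^2,
$$
and $t_E/t_{E'}\notin\Q$ for $E\neq E'$. By Lemma \ref{concurrent}, the vector $(\xi_E)$ satisfies the hypothesis of Lemma \ref{entropy} on every cell of positive density.

By that lemma and Cauchy--Schwarz, \eqref{families} is $O(N^4)$ times the square root of the mean of $(H+1)2^{-|\cS_\beta|}$. For fixed $\beta$ and $E$, the element $\alpha_E$ is uniform on $\cD(\beta)$, and so is equidistributed to every standard modulus. The mean of $2^{-\omega_j(E)}$ over $\alpha$ is therefore $\prod_{p\in\cS_\beta}(1-1/(2p))+o(1)$. This product is at least $2^{-|\cS_\beta|}$. Averaging over $\beta$, we find that \eqref{families} is
$$
\ll N^4\prod_{p\in\cS}\Big(1-\frac{(1-1/p)^2}{2p}\Big)^{1/2}.
$$
The implied constant does not depend on $\cS$, and the product can be made arbitrarily small.
\end{proof}

\section{Quadric surfaces in the cubic}\label{s:quadrics}

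Let $V$ be the affine cone \eqref{fermat}. Given $\tau=(a:b:c)$ with $abc\neq0$, substitute
$$
x_0,x_3=\tfrac12(A\pm a^2\kappa),\qquad x_1,x_4=\tfrac12(b^2\kappa\pm B),\qquad x_2,x_5=\tfrac12(c^2\kappa\pm C).
$$
After removing a factor $\kappa$, equation \eqref{fermat} becomes
\begin{equation}\label{quadric}
(aA)^2=(bB)^2+(cC)^2+\Delta\kappa^2,\qquad\Delta:=\tfrac13(b^6+c^6-a^6).
\end{equation}
This defines the cone $V_\tau\subset V$ over a quadric surface. We refer to $\{0,3\}$, $\{1,4\}$ and $\{2,5\}$ as the \emph{pairs}.

If $\tau$ is real and $V_\tau$ has a point with positive coordinates, then $\Delta>0$. Indeed, at such a point $A>a^2\kappa>0$, $|B|<b^2\kappa$ and $|C|<c^2\kappa$. Thus $a^6<b^6+c^6+\Delta=a^6+4\Delta$.

\begin{definition}[Admissible]
We call $\tau\in\mathbb P^2(\Q)$ \emph{admissible} if $abc\neq0$, $\Delta>0$, and $a^6-\Delta$ is a non-zero sum of two rational squares.
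\end{definition}

For admissible $\tau$ we take $a>0$, put $K:=\Q(\sqrt{-\Delta})$, and set
$$
aA+bB=|\alpha|^2,\qquad aA-bB=|\beta|^2,\qquad cC+\kappa\sqrt{-\Delta}=\alpha\bar\beta .
$$
This expresses the coordinates as pairwise non-proportional Hermitian forms $L=(L_0,\dots,L_5)$. Over $\Q$ or any $\Q_v$, every non-zero point of $V_\tau$ is a scalar multiple of some $L(u)$.

\begin{lemma}\label{isotropic}
If $\tau$ is admissible, then every $L_j$ is non-degenerate and has a non-trivial zero in $K^2$.
\end{lemma}

\begin{proof}
We must show that each section $x_j=0$ is a smooth conic with a rational point. For the three pairs, these conics are
\begin{gather*}
(bB)^2+(cC)^2=(a^6-\Delta)\kappa^2,\qquad(aA)^2-(cC)^2=(b^6+\Delta)\kappa^2,\\
(aA)^2-(bB)^2=(c^6+\Delta)\kappa^2.
\end{gather*}
The first has a rational point by admissibility. The other two have points with $\kappa=0$.
\end{proof}

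\begin{lemma}[Independence]\label{indep}
Suppose that $abc\Delta\neq0$.
\begin{enumerate}[(i)]
\item The cubes $x_1^3,\dots,x_5^3$ are linearly independent on $V_\tau$.
\item Let $J$ consist of one pair and one index from each of the other pairs. For every $d\geq1$, the powers $x_j^d$ with $j\in J$ are linearly independent on $V_\tau$.
\item A form that does not vanish on $V$ vanishes on $V_\tau$ only for $\tau$ in a proper Zariski closed set. This applies to every non-zero diagonal form of degree $d\neq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), consider a linear relation among all six cubes. The quadric is invariant under changing the sign of $A$, $B$ or $C$. Taking odd parts shows that the relation is a combination of $x_0^3-x_3^3$, $x_1^3+x_4^3$ and $x_2^3+x_5^3$. It is then $\kappa$ times a quadratic form, which must be a multiple of \eqref{quadric}. Comparing the coefficients of $A^2,B^2,C^2$ shows that the relation is a multiple of \eqref{fermat}. This gives (i).

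A diagonal form with at least three terms is irreducible over $\mathbb C$, and one with fewer terms is a product of linear forms. In (ii) the $x_j$ with $j\in J$ are coordinates on the span of $V_\tau$. A relation would therefore force $d=2$, with \eqref{quadric} diagonal in these coordinates. But if $x_1$, say, is unpaired in $J$, then the substitution $B=2x_1-b^2\kappa$ produces a cross term. The other cases are identical.

For (iii), the union of the $V_\tau$ is Zariski dense in the irreducible variety $V$. The last assertion follows from the preceding remark on diagonal forms.
\end{proof}

Admissible quadrics are supplied by the following parametrisation, which is in the style of Mestre \cite{Mestre}.

\begin{lemma}\label{param}
There is $c(s,m)\in\Q(s,m)$, regular along $s=0$ and satisfying $c=\frac{16}{89}s+O(s^2)$, such that for
$$
\tau(s,m):=(1+mc:1:c)
$$
the quantity $a^6-\Delta$ is a sum of two squares in $\Q(s,m)$.
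\end{lemma}

\begin{proof}
We have $a^6-\Delta=g(c)$, where $g(z):=\frac13(4(1+mz)^6-1-z^6)$ and $g(0)=1$. Put
$$
Z_1:=1+e_1t+e_2t^2+e_3t^3,\qquad Z_2:=t+t^2+e_4t^3.
$$
Equating the coefficients of $t,\dots,t^4$ successively determines $e_1,\dots,e_4\in\Q[s,m]$ such that
$$
Z_1^2+Z_2^2-g(st)=t^5(U_0+U_1t),\qquad U_0,U_1\in\Q[s,m].
$$
At $s=0$ we find $(e_1,e_2,e_3,e_4)=(0,-\frac12,-1,-\frac58)$, and hence $U_0=-\frac14$ and $U_1=\frac{89}{64}$. Take $t:=-U_0/U_1$ and $c:=st$.
\end{proof}

For each place $v$ of $\Q$, fix a sufficiently small $\eta_v>0$. A point $\mathbf x\in V(\Q_v)$ is \emph{graded} if its coordinates are non-zero (positive if $v=\infty$), the ratio $x_2/x_1$ is a square, and
$$
|x_0/x_1-1|_v,\ |x_2/x_1|_v,\ |x_3/x_2|_v,\ |x_4/x_2|_v,\ |x_5/x_2|_v\leq\eta_v .
$$
Such a point lies on $V_{\tau(s,m)}$ for some $s,m\in\Q_v$. To see this, take $b=1$ and $\kappa=x_1+x_4$. Then $(x_0-x_3)/\kappa$ and $(x_2+x_5)/\kappa$ are squares, say $a^2$ and $c^2$. Here $c$ is small and we may take $a=1+O(|c|_v^2)$. So $(c,m)$, with $m:=(a-1)/c$, is close to the origin. The inverse function theorem now supplies $s$.

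\begin{lemma}[Choice of quadric]\label{choice}
There is an absolute constant $w_0$ with the following property. Suppose we are given:
\begin{itemize}
\item a number $w\geq w_0$, and a graded point $\mathbf x_v$ for each $v$ in $\Sigma_0:=\{\infty\}\cup\{p\leq w\}$;
\item a set $\cG$ of at most $w/w_0$ pairs $(p,F)$, where $p>w$ is prime and $F=\sum_{j=1}^5b_jx_j^3$ is an integral form that is non-zero modulo $p$;
\item a proper Zariski closed set $\cZ\subset\mathbb P^2$.
\end{itemize}
Then there are an admissible $\tau\notin\cZ$ and points $\tilde{\mathbf x}_v\in V_\tau(\Q_v)$, for all places $v$, such that:
\begin{enumerate}[(i)]
\item $\tilde{\mathbf x}_v$ is as close as we wish to $\mathbf x_v$ for $v\in\Sigma_0$;
\item for $p>w$ the coordinates of $\tilde{\mathbf x}_p$ are units, and so is $F(\tilde{\mathbf x}_p)$ whenever $(p,F)\in\cG$;
\item $K$ is ramified at some prime $p'>w$.
\end{enumerate}
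\end{lemma}

\begin{proof}
We take $\tau=\tau(s,m)$, and first prescribe $(s,m)$ approximately at finitely many places. At $v\in\Sigma_0$ we use the parameters of $\mathbf x_v$. Keeping $B,C,\kappa$ fixed and solving for $A$ then gives (i). This also ensures that $\Delta>0$.

At the primes occurring in $\cG$ we use one fixed rational pair $(s_0,m_0)$ for which $abc\Delta\neq0$. For $p>w_0$ the corresponding quadric is smooth modulo $p$, and Lemma \ref{indep}(i) remains true modulo $p$. This surface has at least $p^2$ points over $\mathbb F_p$, and each coordinate and each $F$ vanishes at $O(p)$ of them. Hensel's lemma gives (ii) at these primes.

At one further large prime $p'$ we use $(s,m)=(p',1)$. Then $c$ and $\Delta$ both have valuation $1$, which gives (iii).

Enlarge $\cZ$ to contain the locus $abc(a^6-\Delta)=0$. By weak approximation, choose $m\in\Q^\times$ close to the prescribed values and such that the curve $s\mapsto\tau(s,m)$ does not lie in $\cZ$. Then choose $s\in\Q$ close to the prescribed values, with $\tau\notin\cZ$. At each remaining prime where $m$ is not a unit, we also take $s$ so small that $c,mc\in p\Z_p$.

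Now scale $a,b,c$ to be coprime integers. Any prime $p>w$ not occurring in $\cG$ divides at most one of them. So the reduction of \eqref{quadric} has rank at least $3$, unless $p\mid\Delta$ and $p\mid abc$. In that case it is a product of two distinct linear forms over $\mathbb F_p$, since $p\mid a$ would force $b^6+c^6\equiv0$, making $-1$ a square. In every case there is a geometrically irreducible component over $\mathbb F_p$ that is not one of the hyperplanes $x_j=0$. It has $\gg p^2$ smooth points, of which $O(p)$ lie on these hyperplanes. Hensel's lemma completes (ii).
\end{proof}

\section{Weights on a quadric}\label{s:weights}

A \emph{quadric measure} on $V_\tau$ is a probability measure on integer points which is a finite linear combination, with non-negative coefficients, of images of non-negative tame weights under maps $u\mapsto kL(u)$ with $k\in\Q_{>0}$. Its \emph{local law} is the joint distribution of $\mathbf x/X\in\R^6$ and the images of $\mathbf x$ in $\Z_p^6$.

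Take $\tau$ and $\tilde{\mathbf x}_v$ from Lemma \ref{choice}, and assume that $\tilde{\mathbf x}_p$ is integral for $p\leq w$. Let $\Sigma$ be a finite set of places containing $\Sigma_0$, the primes in $\cG$, the primes ramified in $K$, and the primes at which some $L_j$ fails to be integral and non-singular as a quaternary form on $\cO^2$. Let $Q$ be a multiple of $8$ whose prime factors are exactly the primes up to $w$. Equip
$$
U:=[1,\tfrac54]\times\prod_{p\leq w}(1+Q\Z_p)\times\prod_{p\in\Sigma,\ p>w}\Z_p
$$
with the uniform probability measure. Let $\chi(\sigma):=\prod_{p\in\Sigma}(\sigma_p,-\Delta)_p$ be the product of Hilbert symbols. Since $p'$ is ramified, its factor has mean zero. Hence $1+\chi$ and $1-\chi$ are probability densities on $U$.

Suppose that $\tilde x_{j,\infty}\in(\frac54\rho_j,\frac32\rho_j)$ for some $\rho_j>0$, and put
$$
Z_j:=\big\{z\in[\rho_jX,2\rho_jX]:z\in\tilde x_{j,p}(1+Q\Z_p)\text{ for all }p\leq w\big\}.
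$$

\begin{lemma}\label{weights}
For any $0<\eps'<1/2$ and any sufficiently small neighbourhoods of the $\tilde{\mathbf x}_v$ $(v\in\Sigma)$, there is a quadric measure $\mu$ on $V_\tau\cap\prod_jZ_j$ with the following properties.
\begin{enumerate}[(i)]
\item Up to $\eps'$ in total variation, the local law of $\mu$ at $\Sigma$ is that of $\sigma\mathbf x'$. Here $\mathbf x'$ is a random point of the given neighbourhoods, and $\sigma\in U$ is independent of $\mathbf x'$, with density $1+\chi$ or $1-\chi$. The components outside $\Sigma$ are independent of those at $\Sigma$.
\item For every bounded function $g$ and every $j$,
$$
\E_\mu|g(x_j)|\ll\big(\E_{z\in Z_j}|g(z)|^2\big)^{1/2}+o(1),
$$
with an absolute implied constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tilde{\mathbf x}_v=k_vL(u_v)$ for $v\in\Sigma$, with $k_\infty=1$, and take small balls $B_v$ about $u_v$. Let $\mathbf x'_v:=k_vL(u'_v)$, with $u'_v$ uniform in $B_v$.

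Restrict $\sigma$ by the condition $\chi((\sigma_pk_p)_p)=1$. Consider the id\`ele with components $\sigma_pk_p$ at the primes of $\Sigma$, and $1$ elsewhere. By class field theory it equals $k\,\mathrm N(\nu)$ for some $k\in\Q_{>0}$ and some id\`ele $\nu$ of $K$. Let $u\in K^2$ be subject to
$$
u\in\nu_pB_p\quad(p\in\Sigma),\qquad u\in\nu_p(\cO\otimes\Z_p)^2\quad(p\notin\Sigma).
$$
Weight it so that $u/N$ is distributed as $(\sigma_\infty/k)^{1/2}u'_\infty$, with $\sigma_\infty$ uniform in $[1,\frac54]$. This is a tame weight.

The point $kL(u)$ has local law $\sigma\mathbf x'$ at $\Sigma$. At each $p\notin\Sigma$ it has the law of $L(u')$, with $u'$ uniform in $(\cO\otimes\Z_p)^2$. These laws are unchanged when the finite part of $\sigma$ is multiplied by a unit close to $1$. After discarding those $\sigma$ with a component of very large valuation, the average over $\sigma$ is therefore a finite one. This defines $\mu$ and proves (i).

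For (ii), consider one of the finitely many components of $\mu$. The local law of $x_j$ has a density $\varrho=\prod_v\varrho_v$. The equation $L_j(u)=L_j(u')$ is a non-singular quadric in eight variables, so the Hardy--Littlewood formula holds for it, with congruence conditions and real weights \cite{Birch}. This formula says that the marginal of $x_j$ has $L^2$-norm $\|\varrho\|_2+o(1)$. But $\varrho$ is the projection of this marginal onto the functions of $z/X$ and the residues of $z$. Hence the marginal equals $\varrho$ in $L^2$. By linearity the same holds for $\mu$.

It remains to bound the local densities of $\mu$. For $p\leq w$, the coordinate $\sigma_px'_{j,p}$ is uniform on $\tilde x_{j,p}(1+Q\Z_p)$ when $\sigma$ is uniform. For the other $p\in\Sigma$ it is uniform on $\Z_p$, because $x'_{j,p}$ is a unit. The real density is $O(1/\rho_j)$ and is supported in $[\rho_j,2\rho_j]$. The factor $1\pm\chi$ and the discarded set together cost a factor of at most $4$.

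For $p\notin\Sigma$, the form $L_j$ is non-singular in four variables, whence $\|\varrho_p\|_2^2=1+O(p^{-2})$. The density of $x_j$ relative to the uniform measure on $Z_j$ therefore has $L^2$-norm $O(1)$, and (ii) follows from Cauchy--Schwarz.
\end{proof}

\section{Nilsequences on a quadric}\label{s:nil}

We use two results from higher order Fourier analysis. Nilmanifolds $G/\Gamma$ are standard, with $G$ connected and simply connected, while polynomial sequences are limit objects.

The first is the inverse theorem of Green, Tao and Ziegler \cite{GTZ}. It says that a bounded function on $[2X]$ is uniform if and only if it is orthogonal to all nilsequences.

The second is the factorisation theorem of Green and Tao \cite[Theorems 1.19 and 10.2]{GT}, in the limit form of \cite[Appendix D]{GTZ}. We need it only for boxes with comparable sides. A polynomial sequence in $G$, in variables $u$ of size $O(Y)$, can be written as $g=g_{\mathrm{sm}}\,g'\,g_{\mathrm{rat}}$, where:
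\begin{itemize}
\item $g_{\mathrm{sm}}$ is infinitesimally close to a continuous function of $u/Y$;
\item $g_{\mathrm{rat}}\Gamma$ is periodic and takes rational values;
\item $g'$ takes values in a connected rational subgroup $H$, and is totally equidistributed in $H/(H\cap\Gamma)$.
\end{itemize}
In particular, suppose that a normal subgroup of $G$ lies in $H$. Then it preserves the distribution of $g\Gamma$ with respect to any tame weight.

\begin{proposition}[Reduction to the cubic factor]\label{nil}
Let $f_0,\dots,f_5:[2X]\to[-1,1]$, and let $\eps>0$ and $C\geq1$. There is a proper Zariski closed set $\cZ\subset\mathbb P^2$ with the following property. Let $\tau\notin\cZ$ be admissible, and let $\mu$ be a quadric measure on $V_\tau\cap[2X]^6$ whose marginals satisfy $\E_\mu|g(x_j)|\leq C\|g\|_{L^2[2X]}+o(1)$ for all bounded $g$. Then
$$
\E_\mu\prod_jf_j(x_j)=\E_\mu\prod_jf_j^\sharp(x_j)+O(\eps).
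$$
\end{proposition}

\begin{proof}
Project $f_j$ onto the closed span of the nilsequences. This span contains all square-integrable functions measurable in the cubic factor. By the inverse theorem, the remainder is uniform. The projection is bounded by $1$, and lies within $\eps/C$ in $L^2$ of a nilsequence $\psi_j$ bounded by $1$. In particular $\|\psi_j^\sharp-f_j^\sharp\|_2\leq\eps/C$.

By Lemma \ref{isotropic} and Proposition \ref{control}, we may discard the uniform parts one at a time. By the hypothesis on the marginals, it then suffices to prove the proposition for the $\psi_j$. The factorisation theorem allows us to write
$$
\psi_j(x)=\Psi_j\big(x/X,\ x\bmod q,\ g_j(x)\Gamma_j\big),
$$
with $\Psi_j$ continuous and $g_j$ totally equidistributed in $G_j/\Gamma_j$. For a non-trivial horizontal character $\eta_j$ of $G_j$, the polynomial $\eta_j\circ g_j$ is then not major.

\emph{Removing the commutator subgroups.} Consider one component of $\mu$. Factorise the sequence $u\mapsto(g_j(kL_j(u)))_j$ in $\prod_jG_j$, and let $H$ be the resulting subgroup.

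We claim that $H$ projects onto $\prod_{j\in J}G_j$ for every $J$ as in Lemma \ref{indep}(ii). If not, some non-trivial horizontal character $(\eta_j)_{j\in J}$ annihilates $H$. By Weyl's theorem, the polynomial $\sum_{j\in J}\eta_j\circ g_j(kL_j(u))$ is then major. Its part of degree $2d$ is $k^d\sum_j\theta_{j,d}L_j^d$, where $\theta_{j,d}$ is the coefficient of $x^d$ in $\eta_j\circ g_j$. The $L_j^d$ are linearly independent, so every $\theta_{j,d}$ vanishes in $\V_d$. Thus every $\eta_j\circ g_j$ is major, a contradiction.

Label the pairs as $\{j,j'\}$, $\{i,i'\}$ and $\{l,l'\}$, and let $y,y'\in G_j$. By the claim, some $h\in H$ has components $(y,1,1,1)$ at $(j,j',i,l)$. Likewise, some $h'\in H$ has components $(y',1,1)$ at $(j,i',l')$. The commutator $[h,h']$ equals $[y,y']$ at $j$ and is trivial elsewhere. Therefore $H\supset\prod_j[G_j,G_j]$.

We may thus replace each $\Psi_j$ by its average over the orbits of $[G_j,G_j]$ without changing the $\mu$-average. This does not change $\psi_j^\sharp$ either. Indeed, the subgroup obtained by factorising $(g_j(x),\theta x^3)$ projects onto $G_j$, and so contains $[G_j,G_j]\times\{0\}$.

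\emph{Removing the other phases.} Each $\Psi_j$ now factors through a torus. Up to a uniform error $\eps$, we may therefore replace $\psi_j$ by a finite sum of terms $a(x)e(P(x))$. Here $P$ is a polynomial, and $a$ is a continuous function of $x/X$ and a residue of $x$. This approximation does not depend on $\tau$ or $\mu$.

If the coefficients of $P$ vanish in $\V_d$ for all $d\geq1$ with $d\neq3$, then the term is measurable in the cubic factor. Otherwise it is orthogonal to that factor, by Weyl's theorem.

Expand the product over $j$, and consider a tuple $(P_0,\dots,P_5)$ containing a polynomial of the second kind. For some $d\neq3$, the coefficients of $x^d$ form a non-zero element of $\V_d^6$. A suitable $\Q$-linear functional $\V_d\to\Q$ turns this into a non-zero diagonal form of degree $d$. Let $\cZ$ contain every $\tau$ for which one of these finitely many forms vanishes on $V_\tau$; Lemma \ref{indep}(iii) permits this.

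For $\tau\notin\cZ$ the polynomial $\sum_jP_j(kL_j(u))$ is not major, so the tuple contributes $o(1)$. The remaining tuples make up the product of the conditional expectations.
\end{proof}

\section{The $W$-trick and the linear problem}\label{s:W}

Fix a colouring $\N=\mathcal C_1\cup\dots\cup\mathcal C_r$, and extend it to the ultrapower. Let $\Pi\subset[0,1]^r$ be the simplex of probability vectors. For a limit positive integer $\ell$ and an unbounded $Y$, define
$$
f_{\ell,Y}:[Y,2Y]\to\Pi,\qquad f_{\ell,Y}(y):=\big(1_{\mathcal C_1}(\ell y),\dots,1_{\mathcal C_r}(\ell y)\big).
$$
Here $\sharp$ refers to the cubic factor at scale $Y$.

\begin{definition}[Model]
A \emph{model of complexity $M$} on $[Y,2Y]$ is a function
$$
h(y)=H\big(y/Y,\ y\bmod M!,\ \theta_1y^3,\dots,\theta_My^3\big).
$$
Here $H:[1,2]\times\Z/M!\Z\times\T^M\to\Pi$ is $M$-Lipschitz in its first variable, and is a trigonometric polynomial of degree at most $M$ in each of the last $M$ variables.
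\end{definition}

In the next lemma it is essential that $M$ be chosen before the dilations.

\begin{lemma}\label{models}
Given $\eps>0$ and $n\in\N$, there is $M\in\N$ with the following property. For any $k_1,\dots,k_n\in\N$ and $q_1,\dots,q_n\in\Q_{>0}$, there are $\ell$ and an unbounded $X$ such that each $f^\sharp_{\ell k_i,q_iX}$ lies within $\eps$ in $L^2$ of a model of complexity $M$.
\end{lemma}

\begin{proof}
Take an unbounded $P$ and put $\Phi:=\{\prod_{p\leq P}p^{e_p}:P\leq e_p\leq2P\}$. Loeb measure on $\Phi\times\Phi$ is invariant under multiplication by $\Q_{>0}\times\Q_{>0}$.

Let $d_M(\ell,Y)$ be the distance in $L^2$ from $f_{\ell,Y}$ to the models of complexity $M$. It is the standard part of a limit function, and so is measurable. By Fej\'er approximation, the models are dense among the $\Pi$-valued functions measurable in the cubic factor. Hence $d_M$ decreases pointwise to $d_\infty:=\|f_{\ell,Y}-f_{\ell,Y}^\sharp\|_2$.

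Choose $M$ so that $d_M^2<d_\infty^2+\eps^2$ outside a set of measure less than $1/n$. Any $n$ translates of this set fail to cover $\Phi\times\Phi$. The result follows, since $\|f-h\|_2^2=d_\infty^2+\|f^\sharp-h\|_2^2$ for every model $h$.
\end{proof}

We now fix parameters. By the finite unions theorem of Folkman, Rado and Sanders \cite[\S3.4]{GRS}, there is $n=n(r)$ with the following property. For every $r$-colouring of the non-empty subsets of $[n]$, there are five disjoint non-empty sets whose non-empty unions all have one colour. Put
$$
c_0:=\tfrac12r^{-7}6^{-n}.
$$
Let $\eps>0$ be small in terms of $r$, and take $M$ from Lemma \ref{models}. Put
\begin{equation}\label{parameters}
T:=(2M+1)^{6M},\qquad w:=w_0T+(T/\eps)^2,\qquad Q:=8\,M!\prod_{p\leq w}p.
\end{equation}
Let $W$ be a large power of $Q$, and let $\rho\in\Q_{>0}$ be small. We require that $|W|_p\leq\eta_p$ for $p\leq w$, and that $\rho$ be small in terms of $\eta_\infty$ and $r$.

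Apply Lemma \ref{models} with $k_i:=W^{2i}$ and $q_i:=\rho^i/k_i$. We obtain $\ell$, $X$ and models $h_1,\dots,h_n$. We call $i$ the \emph{level}.

The sets $\{y:y\in\xi(1+Q\Z_p)\text{ for all }p\leq w\}$, with $\xi\in\N$, are disjoint or equal. They are residue classes whose densities sum to $1$. We may therefore choose $\xi$ so that, at every level, the normalised $L^2$-distance from $h_i$ to $f^\sharp_{\ell k_i,q_iX}$ on this class is at most $\eps\sqrt n$. Change variables to $z=k_iy$, and put
\begin{align*}
Z^{(i)}&:=\big\{z\in[\rho^iX,2\rho^iX]:z\in k_i\xi(1+Q\Z_p)\text{ for all }p\leq w\big\},\\
\mathcal N^{(i)}&:=\big\{m\in[(\rho^iX)^3,(2\rho^iX)^3]:m\in(k_i\xi)^3(1+3Q\Z_p)\text{ for all }p\leq w\big\}.
\end{align*}
The residue of $y$ modulo $M!$ is constant on our class. For $z\in Z^{(i)}$ we thus have $h_i(z/k_i)=h_i^\flat(z^3)$, where $h_i^\flat$ is a $\Pi$-valued function defined on all of $\mathcal N^{(i)}$. Each component of $h_i^\flat(m)$ is a sum of at most $(2M+1)^M$ terms $a(m^{1/3}/X)e(\theta m)$, with $a$ continuous and $|a|\leq1$.

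Choose $t$ uniformly from $[1,\frac54]$. Given $t$, choose $m_1,\dots,m_n$ independently, with $m_i$ uniform on
$$
\big\{m\in\mathcal N^{(i)}:2\leq m/(t\rho^iX)^3\leq3\big\}.
$$
The following averaging argument is in the spirit of Frankl, Graham and R\"odl \cite{FGR}.

\begin{lemma}[The linear count]\label{linear}
There are a colour $e\in[r]$ and levels $i_0=i_1<i_2<\dots<i_5$ such that, with $n_j:=m_{i_j}$ for $1\leq j\leq5$ and $n_0:=n_1+\dots+n_5$,
$$
\E\prod_{j=0}^5h^\flat_{i_j,e}(n_j)\geq c_0.
$$
Here $h^\flat_{i,e}$ is the component of $h_i^\flat$ indexed by $e$.
\end{lemma}

\begin{proof}
For non-empty $I\subset[n]$ put $m_I:=\sum_{i\in I}m_i$. Our choices of $W$ and $\rho$ ensure that $m_I\in\mathcal N^{(\min I)}$. Colour $I$ by a component of $h^\flat_{\min I}(m_I)$ that is at least $1/r$.

There are always disjoint sets $I_1,\dots,I_5$ that have the same colour as their union $I_0$. Order them by their least elements $i_j$. There are at most $r6^n$ possibilities for the sets and the colour. For one of them, therefore,
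$$
\E\prod_{j=0}^5h^\flat_{i_j,e}(m_{I_j})\geq r^{-7}6^{-n}=2c_0.
$$
Condition on $t$ and on all $m_i$ other than $m_{i_1},\dots,m_{i_5}$. For $j\geq1$, the variable $m_{I_j}$ is then a translate of $m_{i_j}$ along its own progression, by a proportion $O(\rho^3)$ of the length. So $(m_{I_1},\dots,m_{I_5})$ and $(n_1,\dots,n_5)$ differ by $O(\rho^3)$ in total variation. This is at most $c_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

It suffices to prove the second assertion, since the first is the case $G=\prod_{i<j}(x_i-x_j)$. Suppose that $G$ vanishes at every monochromatic solution. By \L o\'s's theorem, the same is true in the ultrapower. We keep the notation of \S\ref{s:W} and Lemma \ref{linear}.

Put $Z_j:=Z^{(i_j)}$, and let $f_j$ be the function $z\mapsto1_{\mathcal C_e}(\ell z)$ restricted to $Z_j$. The set $Z_j$ belongs to the cubic factor, so our choice of $\xi$ gives
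\begin{equation}\label{close}
\E_{z\in Z_j}\big|f_j^\sharp(z)-h^\flat_{i_j,e}(z^3)\big|^2\leq n\eps^2.
\end{equation}

\subsection*{The local main term}
For $n_0=n_1+\dots+n_5$ we may expand
\begin{equation}\label{expansion}
\prod_{j=0}^5h^\flat_{i_j,e}(n_j)=\sum_{l\leq T}a_l\,e\Big(\sum_{j=1}^5\theta_{l,j}n_j\Big),
\end{equation}
where each $a_l$ is a continuous function of $(n_j^{1/3}/X)_j$, bounded by $1$.

Call $l$ \emph{minor} if some $\theta_{l,j}$ is non-zero in $\V_3$. Otherwise $\theta_{l,j}=b_{l,j}+O(X^{-3})$ with $b_{l,j}\in\Q$ for every $j$. In that case call $l$ \emph{smooth} if no denominator of the $b_{l,j}$ has a prime factor exceeding $w$, and \emph{rough} if one does.

The sum of the smooth terms is a continuous function of the $n_j/X^3\in\R$ and the $n_j\in\Z_p$ with $p\leq w$. We write it as $\Theta(\mathbf x)$, where $\mathbf x\in\prod_{v\in\Sigma_0}V(\Q_v)$ has the corresponding cube roots as its coordinates. Here we use that cubing is a measure-preserving bijection from $1+Q\Z_p$ to $1+3Q\Z_p$, with both sets given their Haar probability measures.

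Under the distribution of Lemma \ref{linear}, the minor terms have mean $o(1)$. So do the rough terms, since the $n_j$ with $j\geq1$ are independently equidistributed to moduli composed of primes exceeding $w$.

The law of $\mathbf x$ is that of $\sigma\mathbf x^*$, where $\sigma$ is uniform on $[1,\frac54]\times\prod_{p\leq w}(1+Q\Z_p)$, and $\mathbf x^*$ is an independent random point satisfying
$$
x^*_{j,\infty}\in(\tfrac54\rho^{i_j},\tfrac32\rho^{i_j}),\qquad x^*_{j,p}\in k_{i_j}\xi(1+Q\Z_p)\quad(p\leq w).
$$
The choice of $W$ and $\rho$ makes $\mathbf x^*$ graded at every $v\in\Sigma_0$. In particular $x_2^*/x_1^*$ is a square, because the $k_i$ are squares and $8\mid Q$. By Lemma \ref{linear}, we may fix one such point $\mathbf x^*$ with
\begin{equation}\label{mainterm}
\operatorname{Re}\,\E_\sigma\Theta(\sigma\mathbf x^*)\geq c_0.
\end{equation}

\subsection*{The choice of quadric}
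For each rough $l$, choose a prime $p>w$ dividing one of the denominators. The $p$-part of the phase $e(\sum_jb_{l,j}x_j^3)$ is $e(F_l(\mathbf x)/p^\nu)$, where $\nu\geq1$ and $F_l$ is an integral diagonal cubic in $x_1,\dots,x_5$ that is non-zero modulo $p$. Let $\cG$ be the set of these pairs $(p,F_l)$. Then $|\cG|\leq T\leq w/w_0$.

The bound in Lemma \ref{weights}(ii) implies the hypothesis on marginals in Proposition \ref{nil}, with a constant $C$ that depends only on the densities of the $Z_j$. Let $\cZ$ be the set given by that proposition for $f_0,\dots,f_5$, $\eps$ and this $C$. Enlarge it to contain every $\tau$ for which $G$ vanishes on $V_\tau$.

Apply Lemma \ref{choice} to $\mathbf x^*$, $\cG$ and $\cZ$. Then apply Lemma \ref{weights} with $\eps':=\eps/T$ and $\rho_j:=\rho^{i_j}$. We take all neighbourhoods so small that $|\Theta(\sigma\mathbf x')-\Theta(\sigma\mathbf x^*)|\leq\eps$ throughout, and that $F(\mathbf x'_p)$ is a unit for each $(p,F)\in\cG$. This gives a quadric measure $\mu$.

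\subsection*{Transference}
If $\mathbf x\in V_\tau$ and $\prod_jf_j(x_j)\neq0$, then $\ell\mathbf x$ is a monochromatic solution, and so $G(\mathbf x)=0$. Since $G$ does not vanish on $V_\tau$, this event has $\mu$-measure $o(1)$. Proposition \ref{nil}, Lemma \ref{weights}(ii) and \eqref{close} now give
\begin{equation}\label{small}
\E_\mu\prod_{j=0}^5h^\flat_{i_j,e}(x_j^3)=O(\eps\sqrt n).
\end{equation}
We evaluate the left side using \eqref{expansion}.

For minor $l$, the polynomial $\sum_j\theta_{l,j}(kL_j(u))^3$ is not major, by Lemma \ref{indep}(i). These terms contribute $o(1)$.

For rough $l$, the phase factorises over the places. In the notation of Lemma \ref{weights}(i), its factor at the chosen prime $p$ is $e(\sigma_p^3F_l(\mathbf x'_p)/p^\nu)$, where $F_l(\mathbf x'_p)$ is a unit. We integrate this over $\sigma_p\in\Z_p$, either alone or against $(\sigma_p,-\Delta)_p$. The non-units contribute at most $1/p$. The units contribute $O(p^{-1/2})$ when $\nu=1$, by the bound for Gauss sums, and nothing when $\nu\geq2$. So the rough terms total $O(Tw^{-1/2}+T\eps')$, which is $O(\eps)$ by \eqref{parameters}.

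The smooth terms depend only on the places in $\Sigma_0$. Since $\chi$ has mean zero at $p'\notin\Sigma_0$, the components of $\sigma$ at these places are uniformly distributed. The smooth terms therefore contribute $\E_\sigma\Theta(\sigma\mathbf x^*)+O(\eps)$.

Comparing \eqref{mainterm} with \eqref{small}, we obtain $c_0\ll\eps\sqrt n$, with an absolute implied constant. As $c_0$ and $n$ depend only on $r$, this is a contradiction once $\eps$ is small enough. Theorem \ref{main} follows. \qed

\end{document}
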